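\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}

\newcommand{\ord}{\operatorname{ord}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ee}{\mathbf{e}}

\begin{document}

\title[Extrinsic approximation and digits of rational numbers]{On extrinsic approximation to Cantor sets and the digits of rational numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Schleischitz showed that a rational number $p/q$ outside a missing digit Cantor set of dimension $\Delta$ has distance at least $\exp(-\rho q^{\Delta})$ from it. We replace $q^{\Delta}$ by $\exp((\log q)^{1/2+\epsilon})$, for every denominator $q$. This follows from a counting theorem that needs no assumption on the factorization of $q$. If $\exp((\log q)^{1/2+\epsilon})\leq N\leq \ord_q(b)$, then the first $N$ points $b^np/q$ visit a given interval modulo one at least $N\log N/(\log q)^{1+\epsilon}$ times. Both the range of $N$ and the number of visits are optimal up to $\epsilon$. The main tool is a nearly sharp entropy growth theorem for distributions that are almost invariant under multiplication by $b$.
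\end{abstract}

\maketitle

{\footnotesize Math Subject Classification 2020: 11J71, 11A63, 11B30, 28A80}

\section{Mahler's question on extrinsic approximation}

\subsection{Introduction and notation}

Let $b\geq3$, and let $W\subsetneq\{0,1,\ldots,b-1\}$ have at least two elements. The numbers in $[0,1]$ that admit a base $b$ expansion with digits in $W$ form the \emph{missing digit Cantor set} $C_{b,W}$. The middle third set is $C_{3,\{0,2\}}$. In 1984 Mahler~\cite{mahler} asked for the quality of approximation to its points by rationals inside the set and by rationals outside it. We deal with the second, extrinsic, question in its uniform version: how close to the set can a fraction $p/q$ come without belonging to it? Our results cover the following sets.

\begin{definition}
Let $b\geq2$ be an integer. A \emph{base $b$ Cantor set} is a set $C\subseteq\mathbb{R}$ with empty interior that is the attractor of finitely many maps
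\[
f_j(y)=\pm b^{-k_j}y+t_j,\qquad k_j\in\mathbb{N},\quad t_j\in\mathbb{Q}.
\]
An \emph{address} of $\xi\in C$ is a sequence $(\omega_l)$ with $\xi=\lim_{l\to\infty} f_{\omega_1}\circ\cdots\circ f_{\omega_l}(0)$.
\end{definition}

Every $C_{b,W}$ is of this kind. No separation condition is imposed.

We write $d(C,x)$ for the distance from $x$ to $C$, $\Vert x\Vert$ for the distance from $x$ to $\mathbb{Z}$, $\ord_q(b)$ for the multiplicative order of $b$ modulo $q$, and $\ee(y)=e^{2\pi iy}$. An \emph{interval} $\cI\subseteq\mathbb{R}/\mathbb{Z}$ is always open and non-empty. For $\epsilon>0$ put
\[
T_\epsilon(q)=\exp\bigl((\log q)^{1/2+\epsilon}\bigr).
\]

\subsection{Known results}

Using the intrinsic Dirichlet theorems of Broderick, Fishman and Reich~\cite{bfr} and of Fishman and Simmons~\cite{fs}, Schleischitz obtained the following bound~\cite[Theorem~3.4]{sch}. He asked for an improvement in~\cite[Problem~1]{sch}.

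\begin{theorem}[Schleischitz]\label{old}
Let $C$ be the attractor of finitely many maps $y\mapsto(\pm y+r_j)/q_j$, with integers $r_j$ and $q_j\geq2$, that satisfy the open set condition. Let $\Delta$ be its Hausdorff dimension. Then there is $\rho>0$ with $d(C,p/q)>e^{-\rho q^{\Delta}}$ for all $p/q\notin C$.
\end{theorem}

He also showed that $p/q\in C_{b,W}$ has period length $\ll q^{\Delta}$ \cite[Theorem~4.3]{sch}. For later work on the rationals in $C_{b,W}$ see Shparlinski~\cite{shp} and Chow, Varj\'u and Yu~\cite{cvy}.

For $C_{b,W}$ and restricted denominators, better bounds follow from cancellation in the sums $\sum_{n<N}\ee(ab^n/q)$. Sum-product methods give cancellation for $N\geq q^{\epsilon}$ if $b$ has large order modulo the large divisors of $q$, see Bourgain, Glibichuk and Konyagin~\cite{bgk} and Bourgain~\cite{bourgain}. For powers $q$ of a fixed odd prime, Korobov~\cite{korobov} used Vinogradov's method to reach $\log N\gg(\log q)^{2/3}$. Vandehey~\cite{vandehey} surveys these estimates and treats moduli composed of a fixed set of primes. We obtain the exponent $1/2+\epsilon$ for all $q$, although we prove no cancellation in these sums.

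\section{Extrinsic approximation}\label{s2}

Our main result is the following.

\begin{theorem}\label{main}
Let $C$ be a base $b$ Cantor set and $\epsilon>0$. There is $\rho=\rho(C,\epsilon)$ such that
\[
d\Bigl(C,\frac pq\Bigr)>\exp\Bigl(-\rho\exp\bigl((\log q)^{1/2+\epsilon}\bigr)\Bigr)
\qquad\text{for every }\frac pq\in\mathbb{Q}\setminus C.
\]
Moreover, every $p/q\in C$ has an ultimately periodic address whose preperiod and period have total length at most $\rho T_\epsilon(q)$.
\end{theorem}

The proof uses a limiting argument and gives no explicit $\rho$. It does not cover those sets in Theorem~\ref{old} whose ratios are multiplicatively independent.

A double exponential bound may look weak, but in general it is of the right shape.

\begin{proposition}\label{lower}
Assume $\{0,b-2,b-1\}\subseteq W\subsetneq\{0,\ldots,b-1\}$. Then infinitely many $p/q$ satisfy
\[
0<d\Bigl(C_{b,W},\frac pq\Bigr)<\exp\Bigl(-\exp\bigl((\log q)^{1/3}\bigr)\Bigr).
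\]
\end{proposition}

So the best exponent that works in Theorem~\ref{main} for all base $b$ Cantor sets lies between $1/3$ and $1/2$. We have not been able to determine it.

\begin{problem}
Does Theorem~\ref{main} hold with $1/3$ in place of $1/2$?
\end{problem}

In the stronger counting statement behind Theorem~\ref{main}, to which we now turn, the exponent $1/2$ is optimal.

\section{Base expansions and entropy}\label{s3}

\subsection{Base expansions}

Given $b$, a fraction $p/q$ and an interval $\cI$, let
\[
\cV(N)=\#\{0\leq n<N:\ b^np/q\bmod 1\in\cI\}.
\]
For suitable $\cI$, a lower bound for $\cV(N)$ is a lower bound for the number of occurrences of a given block of digits in the base $b$ expansion of $p/q$.

\begin{theorem}\label{visits}
Let $b\geq2$, an interval $\cI$ and $\epsilon>0$ be given. If $q$ is sufficiently large and coprime to $bp$, then
\[
\cV(N)\geq\frac{N\log N}{(\log q)^{1+\epsilon}}
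\qquad\text{for all integers $N$ with }\ T_\epsilon(q)\leq N\leq\ord_q(b).
\]
\end{theorem}

Nothing is assumed about the prime factors of $q$ or the order of $b$ modulo its divisors. The next theorem shows that neither the exponent $1$ in the count nor the exponent $1/2$ in the range can be lowered.

\begin{theorem}\label{sharp}
Let $b\geq2$.
\begin{enumerate}
\item[(a)] Let $\cI=(1/3,2/3)$, $p=1$ and $q=(b^k-1)^2$ with $k\geq2$. Then $\ord_q(b)\geq\sqrt q$, and $\cV(N)\ll_b N\log N/\log q$ for all $N\geq k$.
\item[(b)] For all $0<\epsilon<1/2$ and $A>0$ there is an interval $\cI$ with the following property. There are fractions $p/q$, with $q$ arbitrarily large and coprime to $bp$, such that $N=\lceil\exp((\log q)^{1/2-\epsilon})\rceil$ satisfies $N\leq\ord_q(b)$ and $\cV(N)\leq N(\log q)^{-A}$.
\end{enumerate}
\end{theorem}

For Theorem~\ref{main} we only need a single visit.

\begin{corollary}\label{orbit}
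There is $c_0=c_0(b,\cI,\epsilon)$ such that the following holds for every rational $x=p/q$. If $b^nx\bmod1\notin\cI$ for $0\leq n\leq c_0T_\epsilon(q)$, then the whole orbit $\{b^nx\bmod 1:n\geq0\}$ has at most $c_0T_\epsilon(q)$ points.
\end{corollary}

\begin{proof}
Let $v=\lceil\log_2q\rceil\ll T_\epsilon(q)$. The reduced denominator $q'$ of $b^vx$ divides $q$ and is coprime to $b$. The orbit has at most $v+\ord_{q'}(b)$ points. By Theorem~\ref{visits} applied to $b^vx$, either $q'\ll1$ or $\ord_{q'}(b)<\lceil T_\epsilon(q')\rceil$.
\end{proof}

For example, suppose that the word $(w_0\ldots w_{N-1})^\infty$ has least period $N$ and omits some base $b$ digit. It represents a rational number whose orbit has $N$ points and misses an interval. Hence for large $N$
\[
\gcd(w_0b^{N-1}+\cdots+w_{N-1},\,b^N-1)\leq b^N\exp\bigl(-(\log N)^{2-\epsilon}\bigr).
\]
The saving in~\cite[Theorem~4.8]{sch} is a fixed power of $N$.

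\subsection{Entropy growth}

Let $G$ be a finite abelian group of order coprime to $b$. We denote Shannon entropy by $H$ and mutual information by $I$.

\begin{definition}
A \emph{source} on $G$ is a $G$-valued random variable $X$ together with a finitely valued random variable $\Omega$, its \emph{side information}. Consider the conditional law of $X$ given $\Omega$ as a random measure on $G$, up to translation. The distribution of this random measure is the \emph{type} of $X$. Sources of the same type are identified.

We call $X$ \emph{symmetric} if $-X=X$. We call it \emph{$\zeta$-invariant} if it is symmetric and the types of $X$ and $bX$ have total variation distance at most $\zeta$.
\end{definition}

\emph{Entropy and mutual information are always conditioned on the side information of all sources involved.} Thus $H(X)$ means $H(X\mid\Omega)$. The \emph{deficiency} of a source on $G$ is
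\[
D(X)=\log|G|-H(X).
\]
For independent sources $X,Y$ and a subgroup $\Gamma\leq G$ we form four new sources. Each keeps the old side information.
\begin{itemize}
\item $X\vee Y$ is the sum $X+Y$.
\item $X\wedge Y$ is $X$, with $X-Y$ added to the side information.
\item $X/\Gamma$ is $X\bmod\Gamma$, a source on $G/\Gamma$.
\item $X|_\Gamma$ is $X$, with $X\bmod\Gamma$ added to the side information. After a translation it is a source on $\Gamma$.
\end{itemize}
The operations $\vee$ and $\wedge$ are commutative and associative. We write $X^{\vee k}$ and $X^{\wedge k}$ for the powers formed from $k$ independent copies.

\begin{theorem}\label{mix}
For $b\geq2$ and $0<\eta\leq1$ there is $s$ such that the following holds for all large $L$. Let $\log|G|\leq L$ and $1/L\leq\lambda\leq1$. Let $X$ be an $L^{-s}$-invariant source on $G$ with
\[
H(X/\Gamma)\geq\lambda\log|G/\Gamma|\qquad\text{for all subgroups }\Gamma\leq G.
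\]
Then $D(X^{\vee r})\leq1$ for some positive integer $r\leq L^{\eta}/\lambda$.
\end{theorem}

Since $H(X^{\vee r})\leq rH(X)$, this is sharp up to the factor $L^\eta$.

The proof has two parts. The first is an inverse theorem for almost invariant sources, Proposition~\ref{inverse}. It follows the strategy by which Gowers, Green, Manners and Tao proved Marton's conjecture~\cite{ggmt,ggmt2}: pass to sums and fibres, and exploit conditional independence when neither helps. Invariance under $b$ takes the place of their bounded torsion.

The second part, Proposition~\ref{ends}, gives the optimal rate of growth for very small and for nearly full entropy. Cohen and Zakharov~\cite{cz} proved a related result in $\mathbb{F}_2^n$ for small entropy. The sources $X\vee X$ and $X\wedge X$ are Ar{\i}kan's polar transforms~\cite{arikan}, and our two parts parallel the ``variance in the middle'' and ``suction at the ends'' of~\cite{bgnrs}. Apart from basic entropy inequalities, the only outside input to Theorem~\ref{mix} is Lemma~\ref{gmt}.

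\section{Proofs}

\subsection{An inverse theorem for almost invariant sources}

Put $X^+=X\vee X$ and $X^-=X\wedge X$. A source obtained from $X$ by $n$ such steps is a \emph{descendant of depth $n$}. Define
\[
\iota(X,Y)=H(X\vee Y)-H(Y)=I(X;X+Y),\qquad\delta(X)=\iota(X,X).
\]
The following rules belong to the usual entropy calculus, compare~\cite{tao,ggmt}.

\begin{lemma}\label{calc}
Let $X,Y,Z$ be symmetric sources.
\begin{enumerate}
\item[(i)] $\iota(X,Y)=H(X)-H(X\wedge Y)\geq0$. In particular $H(X^\pm)=H(X)\pm\delta(X)$.
\item[(ii)] $\iota(X,Y\vee Z)\leq\iota(X,Y)$ and $\iota(X\wedge Z,Y)\leq\iota(X,Y)$.
\item[(iii)] $\iota(X\vee Z,Y)\leq\iota(X,Y)+\iota(Z,Y)$ and $\iota(X,Y\wedge Z)\leq\iota(X,Y)+\iota(X,Z)$.
\item[(iv)] $\iota(X,Z)\leq\iota(X,Y)+\iota(Y,Z)$.
\item[(v)] $\delta(X^+)+\delta(X^-)=2\delta(X)-\kappa(X)$, where for independent copies $X_i$ of $X$
\[
\kappa(X)=I(X_1+X_2;X_1+X_3\mid X_1+X_2+X_3+X_4)\geq0.
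\]
\end{enumerate}
\end{lemma}

\begin{proof}
Claim (i) follows from $H(X)+H(Y)=H(X-Y)+H(X\mid X-Y)$ and symmetry. The first part of (ii) is the data processing inequality. The second holds because conditioning does not increase $H(X+Y)$. Now (iii) follows from the identities
\[
\iota(X\vee Z,Y)=\iota(X,Y\vee Z)+\iota(Z,Y),\qquad
\iota(X,Y\wedge Z)=\iota(X,Y)+\iota(X\wedge Y,Z),
\]
and (iv) from $\iota(X,Z)\leq\iota(X\vee Y,Z)=\iota(X,Y\vee Z)+\iota(Y,Z)$. Finally, by (i),
\[
\delta(X^+)+\delta(X^-)=2\delta(X)-H((X^+)^-)+H((X^-)^+).
\]
Here $H((X^+)^-)=H(X_1+X_2\mid\sum X_i)$ and $H((X^-)^+)=H(X_1+X_2\mid X_1+X_3,X_2+X_4)$. This gives (v).
\end{proof}

Let $U_\Gamma$ be uniform on the subgroup $\Gamma$. The definitions and the chain rule give
\begin{gather}
H(X)=H(X/\Gamma)+H(X|_\Gamma),\qquad D(X)=D(X/\Gamma)+D(X|_\Gamma),\label{chain}\\
X^+/\Gamma=(X/\Gamma)^+,\qquad X^-|_\Gamma=(X|_\Gamma)^-,\label{commute}\\
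\iota(X,U_\Gamma)=H(X/\Gamma),\qquad\iota(U_\Gamma,X)=D(X|_\Gamma).\label{unif}
\end{gather}

Our four operations act on types as Markov kernels, and they commute with multiplication by $-1$ and by $b$. So if $X$ is $\zeta$-invariant and $Y$ is $\zeta'$-invariant, then $X\vee Y$ and $X\wedge Y$ are $(\zeta+\zeta')$-invariant, while $X/\Gamma$ and $X|_\Gamma$ are $\zeta$-invariant.

\begin{lemma}\label{contract}
There are $n_0\in\mathbb{N}$ and $c\in(0,1)$, depending only on $b$, with the following property. If $Y$ is $\zeta$-invariant and $\zeta\log|G|\leq c\,\delta(Y)$, then some descendant $Y'$ of depth at most $n_0$ has $\delta(Y')\leq(1-c)\delta(Y)$.
\end{lemma}

\begin{proof}
Let $m$ be a power of two, and let $n$ be the least power of two with $n\geq2b(1+\log_bm)$. Fix $m$ so large that
\begin{equation}\label{mchoice}
\log_2m\geq6+12\log_2n,
\end{equation}
and let $n_0=3m$. Suppose that the claim fails, so that $\delta=\delta(Y)>0$. We write $\approx$ and $\lesssim$ for equality and inequality up to an error $O_m(c\delta)$.

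By Lemma~\ref{calc}(v) and induction on the depth, every descendant $Y'$ of depth at most $n_0$ has $\delta(Y')\approx\delta$. Hence $\kappa(Y')\approx0$ if the depth is less than $n_0$. Also, if $Y'$ arises from $i$ steps $+$ and $j$ steps $-$, then
\[
H(Y')\approx H(Y)+(i-j)\delta.
\]
Put $h=H(Y)+(m-1)\delta$.

\smallskip
\emph{Step 1: almost independent sums.} Take independent copies $Y_\omega$ of $Y$, indexed by $\omega\in\{0,1\}^m$, and let
\[
S=\sum_\omega Y_\omega,\qquad T_l=\sum_{\omega:\,\omega_l=1}Y_\omega\qquad(1\leq l\leq m).
\]
With $S$ added to the side information, each $T_l$ is a copy of $Z=(Y^{\vee2^{m-1}})^-$, and $H(Z)\approx h-\delta$. The variables $S,T_1,\ldots,T_l$ are functions of the sums $Y_\omega+Y_{\omega'}$ over the edges of the cube in direction $l+1$. Given these edge sums, $T_{l+1}$ is a copy of $(Y^-)^{\vee2^{m-1}}$, whose entropy is also $\approx h-\delta$. Therefore
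\begin{equation}\label{indep}
I(T_{l+1};T_1,\ldots,T_l\mid S)\approx0\qquad(1\leq l<m).
\end{equation}
Form $S',T_l'$ in the same way from a second, independent array. Let
\[
B_l=\sum_{i\leq l}(T_i-T_i'),
\]
with $S,S'$ added to the side information. This source is symmetric, and $H(B_1)=H(Z^+)\approx h$.

\smallskip
\emph{Step 2: $B_l$ grows slowly.} We claim that
\begin{equation}\label{slow}
H(B_l)\lesssim h+(1+4\log_2n)\delta\qquad(1\leq l\leq m).
\end{equation}
For this upper bound we may drop the conditioning on $S,S'$. Each $Y_\omega$ has a coefficient between $0$ and $m$ in $T_1+\cdots+T_l$. Expanding these coefficients in base $b$, we can write
\[
B_l=\sum_{i=1}^n\alpha_iR_i,
\]
where each $\alpha_i$ is of the form $\pm b^j$ with $0\leq j\leq\log_bm$, and each $R_i$ is a sum of at most $2^m$ distinct members of one array. Let $E=Y^{\vee2^m}$ and $F=E^{\vee n}$, and take fresh independent copies $F_1,\ldots,F_n$ of $F$. Then
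\begin{align*}
H(B_l)&\leq H\Bigl(\sum\alpha_i(R_i+F_i)\Bigr)
\leq H\Bigl(\sum\alpha_iF_i\Bigr)+I\bigl((R_i)_i;(R_i+F_i)_i\bigr)\\
&\leq H\Bigl(\sum\alpha_iF_i\Bigr)+\sum_i\bigl(H(R_i+F_i)-H(F_i)\bigr).
\end{align*}
The types of $\alpha_iF$ and $F$ differ by $O_m(\zeta)$. Since $\zeta\log|G|\leq c\delta$, the first term is $\approx H(F^{\vee n})\approx h+(1+2\log_2n)\delta$. Each term of the last sum is at most $\iota(E,F)$. As $\iota(E,E^{\vee k})$ is non-increasing in $k$,
\[
\iota(E,F)\leq\frac{H(F)-H(E)}{n-1}\approx\frac{\delta\log_2n}{n-1}.
\]
This proves \eqref{slow}. Consequently we can fix $1\leq l<m$ with
\begin{equation}\label{incr}
H(B_{l+1})-H(B_l)\lesssim\frac{(1+4\log_2n)\delta}{m-1}.
\end{equation}

\smallskip
\emph{Step 3: $B_l$ absorbs $Z^-$.} Put $B=B_l$, $Z_2=T_{l+1}$ and $Z_3=T'_{l+1}$, with $S,S'$ in the side information. Let $Z_1,Z_4$ be fresh independent copies of $Z$, and let $\Sigma=Z_1+Z_2+Z_3+Z_4$. The $Z_i$ are four independent copies of $Z$, and $I(B;Z_1,\ldots,Z_4)\approx0$ by \eqref{indep}. Hence
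\begin{align*}
H(Z^-\vee B)&=H(Z_1+B\mid Z_1+Z_4)\\
&\lesssim H(Z_1+B\mid Z_1+Z_4,Z_2,Z_3)\\
&\leq H(Z_1+Z_2+B\mid\Sigma)\\
&\lesssim H(Z_1+Z_2+B\mid\Sigma,Z_1+Z_3)\\
&\leq H(Z_2-Z_3+B)=H(B_{l+1}).
\end{align*}
Here the error in the second line is at most $I(B;Z_2,Z_3)$. The error in the fourth line is at most
\[
I(Z_1+Z_2,B;\,Z_1+Z_3\mid\Sigma)\leq\kappa(Z)+I(B;Z_1,\ldots,Z_4).
\]
So $\iota(Z^-,B)$ obeys the bound in \eqref{incr}. With Lemma~\ref{calc}(iii) and \eqref{slow} we get
\[
h+(\log_2m-2)\delta\approx H\bigl((Z^-)^{\vee m}\bigr)\leq H(B)+m\,\iota(Z^-,B)\lesssim h+3(1+4\log_2n)\delta.
\]
By \eqref{mchoice} this says $\delta\leq O_m(c\delta)$, which is false for small $c$.
\end{proof}

For probability measures $\mu,\nu$ on $G$, the entropic Ruzsa distance is
\[
d_{\rm ent}(\mu,\nu)=H(X-Y)-\tfrac12H(X)-\tfrac12H(Y),
\]
where $X,Y$ are independent with laws $\mu,\nu$. It is non-negative and symmetric, and it satisfies the triangle inequality. We quote~\cite[Proposition~1.3]{gmt}.

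\begin{lemma}[Green, Manners, Tao]\label{gmt}
There is an absolute constant $\epsilon_0>0$ such that if $d_{\rm ent}(\mu,\nu)\leq\epsilon_0$, then $d_{\rm ent}(\mu,U_\Gamma)\leq12\,d_{\rm ent}(\mu,\nu)$ for some subgroup $\Gamma$.
\end{lemma}

Call a source on $G$ \emph{$s$-regular} if it is $(2+\log|G|)^{-s}$-invariant. If $Y$ is $s$-regular, then so are $Y/\Gamma$ and $Y|_\Gamma$, and $Y^\pm$ are $(s-1)$-regular.

\begin{proposition}\label{inverse}
There is $c_1=c_1(b)$ such that every $c_1$-regular source $Y$ admits a subgroup $\Gamma$ with
\[
H(Y/\Gamma)+D(Y|_\Gamma)\leq c_1\delta(Y).
\]
\end{proposition}

\begin{proof}
Let $L=2+\log|G|$. Apply Lemma~\ref{contract} repeatedly, as long as the current source has $\delta>\epsilon_0$. Since $\delta(Y)\leq L$, there are $O(\log L)$ applications. So all sources that occur are $L^{O(1)-c_1}$-invariant, and for large $c_1$ the lemma applies each time. We end at a source $Z$ with $\delta(Z)\leq\min\{\epsilon_0,\delta(Y)\}$.

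By Lemma~\ref{calc}, every symmetric $X$ satisfies $\iota(X,X^\pm)+\iota(X^\pm,X)\leq3\delta(X)$ and $\delta(X^\pm)\leq2\delta(X)$. Using Lemma~\ref{calc}(iv) and summing a geometric series, we obtain
\[
\iota(Y,Z)+\iota(Z,Y)\ll_b\delta(Y).
\]
Now $\delta(Z)=\E\,d_{\rm ent}(\mu,\nu)$, where $\mu,\nu$ are drawn independently from the type of $Z$. Fix $\mu$ with $\E_\nu\,d_{\rm ent}(\mu,\nu)\leq\delta(Z)$. Lemma~\ref{gmt} gives $\Gamma$ with $d_{\rm ent}(\mu,U_\Gamma)\leq12\delta(Z)$. Therefore
\[
\iota(Z,U_\Gamma)+\iota(U_\Gamma,Z)=2\,\E_\nu\,d_{\rm ent}(\nu,U_\Gamma)\leq26\,\delta(Z).
\]
The claim follows from Lemma~\ref{calc}(iv) and \eqref{unif}.
\end{proof}

\subsection{Proof of Theorem~\ref{mix}}

Let $Y$ be $s$-regular. We call it
\begin{itemize}
\item \emph{$s$-thin} if $H(Y)>0$ and $H(Y|_\Gamma)\leq H(Y)/s$ whenever $\log|\Gamma|\leq sH(Y)$;
\item \emph{$s$-thick} if $D(Y)>0$ and $D(Y/\Gamma)\leq D(Y)/s$ whenever $\log|G/\Gamma|\leq sD(Y)$.
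\end{itemize}
A sequence of sources, on varying groups, is \emph{thin} if its terms are $s$-thin with $s\to\infty$. Equivalently, the entropies are positive, the regularity tends to infinity, and $H(Y|_\Gamma)=o(H(Y))$ for every sequence of subgroups with $\log|\Gamma|=O(H(Y))$. \emph{Thick} sequences are defined likewise. We suppress the index of a sequence and discard finitely many terms when necessary.

\begin{proposition}\label{ends}
Along a thin sequence, $H(Y^+)=(2-o(1))H(Y)$. Along a thick sequence, $D(Y^+)=o(D(Y))$.
\end{proposition}

\begin{proof}
We begin with thin sequences, and may assume that one exists. Let
\[
\beta=\lim_{s\to\infty}\ \inf\{\delta(Y)/H(Y):\ Y\text{ is $s$-thin}\}\in[0,1].
\]
Every thin sequence has $\liminf\delta(Y)/H(Y)\geq\beta$. Call a thin sequence \emph{extremal} if this ratio tends to $\beta$. Extremal sequences exist. We must show that $\beta=1$, so assume $\beta<1$ and let $Y$ be extremal.

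First we check that $\beta>0$. The subgroup from Proposition~\ref{inverse} has
\[
\log|\Gamma|=H(Y|_\Gamma)+D(Y|_\Gamma)=O(H(Y)).
\]
By thinness, $c_1\delta(Y)\geq H(Y/\Gamma)=(1-o(1))H(Y)$. So $\beta\geq1/c_1$.

Next we show that $Y^-$ and $Y^+$ are thin. We have $H(Y^\pm)\sim(1\pm\beta)H(Y)$. Let $\log|\Gamma|=O(H(Y))$. By \eqref{commute}, $H(Y^-|_\Gamma)\leq H(Y|_\Gamma)=o(H(Y))$, so $Y^-$ is thin. The sequence $Y/\Gamma$ is thin as well. Indeed $H(Y/\Gamma)\sim H(Y)$, and for $\Gamma'\supseteq\Gamma$
\[
H\bigl((Y/\Gamma)|_{\Gamma'/\Gamma}\bigr)=H(Y/\Gamma)-H(Y/\Gamma')\leq H(Y|_{\Gamma'}).
\]
By \eqref{commute} and the definition of $\beta$ it follows that
\[
H(Y^+/\Gamma)\geq(1+\beta-o(1))H(Y)=H(Y^+)-o(H(Y)).
\]
By \eqref{chain}, $Y^+$ is thin.

Consequently $\delta(Y^\pm)\geq(\beta-o(1))H(Y^\pm)$. On the other hand, Lemma~\ref{calc}(v) gives
\[
\delta(Y^+)+\delta(Y^-)\leq2\delta(Y)=(\beta+o(1))\bigl(H(Y^+)+H(Y^-)\bigr).
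\]
So both $Y^+$ and $Y^-$ are extremal. Fix $i,j\geq1$ and put $V=Y^{\wedge2^j}$. By induction,
\[
H(V^{\vee2^i})\sim(1+\beta)^i(1-\beta)^jH(Y).
\]

We now bound this entropy in another way. By Lemma~\ref{calc}(iii),
\[
H(V^{\vee2^i})\leq H(Y)+2^i\iota(V,Y).
\]
The numbers $\iota(Y^{\wedge k},Y)=H(Y^{\wedge k})-H(Y^{\wedge(k+1)})$ are non-increasing in $k$, by Lemma~\ref{calc}(ii). Summing them over $2^{j-1}\leq k<2^j$ gives $\iota(V,Y)\leq2^{1-j}H(Y^{\wedge2^{j-1}})$. In the limit we obtain
\[
(1+\beta)^i(1-\beta)^j\leq1+2^{i+1-j}(1-\beta)^{j-1}.
\]
Write $1-\beta=2^{1-x}$ with $1<x<\infty$, and take $i=\lfloor xj\rfloor$. The right side is then at most $1+2^x$. Letting $j\to\infty$ we find $(1+\beta)^x2^{1-x}\leq1$, that is,
\[
\psi(x):=2^{-x}+2^{-1/x}\geq1.
\]
But $\psi<1$ on $(1,\infty)$. To see this, note that $\psi'$ has the sign of $\varphi(x)=(x-1/x)\log2-2\log x$. We have $\varphi(1)=0$, and $x^2\varphi'(x)=(x^2+1)\log2-2x$ is negative at $1$ and has exactly one zero in $(1,\infty)$. So $\varphi$ is first negative and then positive. Thus $\psi$ first decreases and then increases, while $\psi(1)=\psi(\infty)=1$. This contradiction proves $\beta=1$.

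For thick sequences we must show $\delta(Y)\sim D(Y)$. Make the exchanges
\[
H\leftrightarrow D,\quad\vee\leftrightarrow\wedge,\quad Y^+\leftrightarrow Y^-,\quad Y/\Gamma\leftrightarrow Y|_\Gamma,\quad|\Gamma|\leftrightarrow|G/\Gamma|,\quad\iota(X,Y)\leftrightarrow\iota(Y,X),
\]
and reverse the inclusions of subgroups. These exchanges swap the definition of $\iota$ with Lemma~\ref{calc}(i). They preserve Lemma~\ref{calc}(ii) and (iii), the inequality $\delta(Y^+)+\delta(Y^-)\leq2\delta(Y)$, the formulas \eqref{chain} and \eqref{commute}, and Proposition~\ref{inverse}. The formula for $\Gamma'\supseteq\Gamma$ becomes
\[
D\bigl((Y|_\Gamma)/\Gamma'\bigr)=D(Y|_\Gamma)-D(Y|_{\Gamma'})\leq D(Y/\Gamma')\qquad(\Gamma'\subseteq\Gamma),
\]
which holds by \eqref{chain}. Nothing else was used, so the same proof applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mix}]
We may assume $G\neq0$. Put $\theta=\eta/4$ and
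\[
\lambda(Y)=\min_{\Gamma\neq G}\frac{H(Y/\Gamma)}{\log|G/\Gamma|}.
\]
Note that $\lambda(Y^+)\geq\lambda(Y)$. We claim that there are $\lambda_0,\sigma\in(0,1)$ and $n,s_0\in\mathbb{N}$, depending only on $b$ and $\eta$, such that every $s_0$-regular $Y$ on a non-trivial group has these properties:
\begin{enumerate}
\item[(1)] If $0<\lambda(Y)\leq\lambda_0$, then $\lambda(Y^+)\geq2^{1-\theta}\lambda(Y)$.
\item[(2)] If $\lambda(Y)\geq1-\sigma$, then $D(Y^+)\leq2^{-1/\theta}D(Y)$.
\item[(3)] If $\lambda(Y)\geq\lambda_0$, then $\lambda(Y^{\vee2^n})\geq1-\sigma$.
\end{enumerate}

Suppose (1) fails for all choices of the constants. Then there is a sequence of counterexamples whose regularity tends to infinity and with $\alpha=\lambda(Y)\to0$. After passing to non-trivial quotients, we have $H(Y/\Gamma)\geq\alpha\log|G/\Gamma|$ for all $\Gamma$, and
\begin{equation}\label{counter}
H(Y)\leq H(Y^+)<2^{1-\theta}\alpha\log|G|.
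\end{equation}
Choose $\Gamma$ to minimize $H(Y/\Gamma)+\sqrt\alpha\log|\Gamma|$. Comparison with the trivial subgroup gives $\log|\Gamma|\leq2\sqrt\alpha\log|G|$, so $H(Y/\Gamma)\geq(1-o(1))\alpha\log|G|$. Comparison with $\Gamma'\supseteq\Gamma$ gives
\[
H(Y/\Gamma)-H(Y/\Gamma')\leq\sqrt\alpha\log|\Gamma'/\Gamma|.
\]
Thus $Y/\Gamma$ is thin. Proposition~\ref{ends} yields $H(Y^+)\geq H((Y/\Gamma)^+)\geq(2-o(1))\alpha\log|G|$, contrary to \eqref{counter}.

If (2) fails for all choices, there is a sequence of counterexamples whose regularity tends to infinity and with $\sigma\to0$. Then $D(Y)>0$ and $D(Y/\Gamma)\leq\sigma\log|G/\Gamma|$ for all $\Gamma$. So the sequence is thick, which contradicts Proposition~\ref{ends}.

For (3), pass to any non-trivial quotient and call it $G$ again. Some $V=Y^{\vee2^i}$ with $0\leq i<n$ has $\delta(V)\leq n^{-1}\log|G|$. With $\Gamma$ from Proposition~\ref{inverse},
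\[
D(Y^{\vee2^n})\leq D(V)\leq\log|G/\Gamma|+D(V|_\Gamma)\leq\frac{H(V/\Gamma)+D(V|_\Gamma)}{\lambda_0}\leq\frac{c_1\log|G|}{n\lambda_0}.
\]
This proves (3) for $n\geq c_1/(\sigma\lambda_0)$ and $s_0\geq c_1+n$.

Now start from $X$ and apply the step $Y\mapsto Y^+$ repeatedly, using first (1), then (3), then (2). The deficiency is at most $1$ after no more than
\[
\frac{\log_2(1/\lambda)}{1-\theta}+\theta\log_2L+O_{b,\eta}(1)
\]
steps. Since $\lambda\geq1/L$, the corresponding number of summands is $r\leq L^\eta/\lambda$ for large $L$. As $r\leq L^2$, all sources on the way are $L^{2-s}$-invariant. So they are $s_0$-regular if $s$ is large.
\end{proof}

\subsection{Proof of Theorem~\ref{visits}}

We first show that near uniformity of a sum survives when the summands are multiplied by small non-zero integers, even if these are chosen after the summands are known.

\begin{lemma}\label{mult}
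Let $K\in\mathbb{N}$ and $\eta>0$, and let $L=\log q$ be large. Let $\Gamma\leq\mathbb{Z}/q\mathbb{Z}$. Let $X_1,\ldots,X_t$ be independent copies of a source on $\mathbb{Z}/q\mathbb{Z}$ whose side information determines its value modulo $\Gamma$. Assume that $t=rR$ with positive integers $r$ and $R\geq L^\eta$, and that
\[
H(X_1+\cdots+X_r)\geq\log|\Gamma|-1.
\]
Let $\mathbf h=(h_1,\ldots,h_t)$ be any random integer vector with $0<|h_i|\leq K$, possibly dependent on everything else. Then
\[
H(h_1X_1+\cdots+h_tX_t\mid\mathbf h)\geq\log|\Gamma|-O_{K,\eta}(t).
\]
\end{lemma}

\begin{proof}
In this proof all entropies are also conditioned on $\mathbf h$. This lowers any entropy by at most $\tau=t\log(2K)$. Hence
\[
\sum_iH(X_i)-H(X_1,\ldots,X_t)\leq\tau.
\]
For each value of the conditioning, such a difference cannot increase when variables are omitted, grouped, or replaced by functions of themselves. So if $V_1,\ldots,V_j$ are functions of disjoint groups of the $X_i$, where groups and functions may depend on $\mathbf h$, then
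\begin{equation}\label{almost}
H(V_1,\ldots,V_j)\geq\sum_iH(V_i)-\tau,\qquad H(V_1+V_2)\geq H(V_1\mid V_2)\geq H(V_1)-\tau.
\end{equation}

Split the indices into $R$ blocks of size $r$. For a set $J$ of blocks, let $Z_J$ be the sum of $h_iX_i$ over these blocks. Let $D_k$ be the average of $\log|\Gamma|-H(Z_J)$ over all $J$ of size $k$. Each $Z_J$ lies in a known coset of $\Gamma$, so $0\leq D_k\leq L$. By \eqref{almost}, $D_{k'}\leq D_k+\tau$ for $k'\geq k$.

Put $d=K!$ and $n=Kd$. Fix a block $a$, and let $\mathbf X_a=(X_i)_{i\in a}$. Define
\[
V_h=\sum_{i\in a,\ h_i=h}hX_i,\qquad P_\pm=\sum_{h=1}^K\frac dh\,V_{\pm h}.
\]
Then $P_+-P_-=d\sum_{i\in a}X_i$. Multiplication by $d$ is at most $d$-to-one on $\mathbb{Z}/q\mathbb{Z}$, so
\[
H(P_+-P_-)\geq\log|\Gamma|-1-\tau-\log d.
\]
Let $nk<R$. Take disjoint sets $J_1,\ldots,J_n$ of $k$ blocks each, not containing $a$, and put $B=\sum_lZ_{J_l}$. As in the proof of the Ruzsa triangle inequality,
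\[
H(P_++B)+H(P_-+B)\geq H(P_+-P_-,\,P_++B)\geq H(P_+-P_-)+H(B\mid\mathbf X_a).
\]
With \eqref{almost} this gives
\begin{equation}\label{ruzsa}
\log|\Gamma|-H(B)\leq\sum_{\pm}\bigl(H(P_\pm+B)-H(B)\bigr)+O(\tau).
\end{equation}

Let $P$ be $P_+$ or $P_-$. We can write $P=V^{(1)}+\cdots+V^{(n)}$, where each $V^{(l)}$ is zero or one of the $V_h$. By data processing and \eqref{almost},
\begin{align*}
H(P+B)-H(B)&\leq I(\mathbf X_a;P+B)\leq I\bigl(\mathbf X_a;(V^{(l)}+Z_{J_l})_l\bigr)\\
&\leq\sum_l\bigl(H(V^{(l)}+Z_{J_l})-H(Z_{J_l})\bigr)+\tau\\
&\leq\sum_l\bigl(H(Z_{J_l\cup\{a\}})-H(Z_{J_l})\bigr)+(n+1)\tau.
\end{align*}
Insert this in \eqref{ruzsa} and average over $a,J_1,\ldots,J_n$. We get
\[
D_{nk}\leq2n(D_k-D_{k+1})+O(\tau).
\]
Now average this over the values $k,k+1,\ldots,2k-1$ of the index. The differences telescope, and we obtain
\[
D_{2nk}\leq\frac{2n}kD_k+O(\tau)\qquad(2nk\leq R).
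\]
Start with $k=\lceil L^{\eta/2}\rceil$ and apply this $\lceil3/\eta\rceil$ times. For large $L$ the indices stay below $R$, and each factor $2n/k$ is at most $L^{-\eta/3}$. Hence $D_R=O(\tau)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{visits}]
We may assume $\epsilon<1/2$. Put $x=p/q$, $L=\log q$, $\ell=\log N$ and $M=\lfloor N/3\rfloor$, so that $L^{1/2+\epsilon}\leq\ell\leq L$. Implied constants depend on $b,\cI,\epsilon$, and $o(1)$ refers to $q\to\infty$. Suppose that
\begin{equation}\label{few}
\cV(N)<N\ell/L^{1+\epsilon}.
\end{equation}
There is a continuous real function of mean zero on $\mathbb{R}/\mathbb{Z}$ that equals $1$ outside $\cI$. Taking a Fej\'er mean, we fix a real trigonometric polynomial
\[
g(y)=\sum_{0<|h|\leq K}\gamma_h\ee(hy)\qquad\text{with}\qquad|g(y)-1|\leq\tfrac18\quad\text{for }y\notin\cI.
\]
Let $A=1+\sum|\gamma_h|$.

\smallskip
\emph{Step 1: a factorization $q=q_1q_2$.} Let $u=(\sigma,j,n)$ be uniform on $\{\pm1\}\times\{0,\ldots,M-1\}^2$. On $G=\mathbb{Z}/q\mathbb{Z}$ consider the source
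\[
X=X(u)=\sigma b^{j+n},\qquad\text{with side information }(\sigma,j).
\]
It is $1/M$-invariant. Put $\lambda=\ell/(10L)$, and choose a subgroup $\Gamma$ that minimizes $H(X/\Gamma)+\lambda\log|\Gamma|$. Let
\[
q_1=|G/\Gamma|,\qquad q_2=|\Gamma|,\qquad k_i=\ord_{q_i}(b).
\]
Comparison with $G$ gives $H(X/\Gamma)\leq\ell/10$. Given $(\sigma,j)$, no value of $X\bmod q_1$ has probability above $1/k_1+1/M$. Therefore $1/k_1+1/M\geq N^{-1/10}$, and so
\[
k_1\leq2N^{1/10}.
\]
Comparison with $\Gamma'\subseteq\Gamma$ gives
\[
H\bigl((X|_\Gamma)/\Gamma'\bigr)=H(X/\Gamma')-H(X/\Gamma)\geq\lambda\log|\Gamma/\Gamma'|.
\]
Since $M$ exceeds every fixed power of $L$, Theorem~\ref{mix} applies to $X|_\Gamma$. It yields $r\leq L^{\epsilon/4}/\lambda$ with $D((X|_\Gamma)^{\vee r})\leq1$. Put $t=r\lceil L^{\epsilon/4}\rceil$. Then $t\ll L^{1+\epsilon/2}/\ell$. By $\ell\geq L^{1/2+\epsilon}$ and \eqref{few},
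\begin{equation}\label{tsmall}
t\log t=o(\ell),\qquad t\,\cV(N)/M=o(1).
\end{equation}

\smallskip
\emph{Step 2: choice of the multipliers.} We work with functions of $m\in\{0,\ldots,M-1\}$, and write $\E_m$ for their mean. For $z\in G$ and $u=(\sigma,j,n)$ let
\[
e_z(m)=\ee(zb^mx),\qquad g_u(m)=g(b^{j+n+m}x)=\sum_{0<|h|\leq K}\gamma_{\sigma h}\,e_{hX(u)}(m).
\]
Call a set $E$ of values of $u$ \emph{large} if it has probability at least $1/(2t)$. For large $E$ put
\[
\phi_E=4\,\E(g_u-1\mid u\in E).
\]
For each $m$, the point $b^{j+n+m}x$ lies in $\cI$ with probability at most $\cV(N)/M$. So \eqref{tsmall} gives $|\phi_E(m)|\leq1/2+o(1)\leq1$ for all $m$. Define a seminorm by
\[
\Vert F\Vert_*=\sup\bigl\{2^{-k}\,|\E_m\,F\phi_{E_1}\cdots\phi_{E_k}|:\ k\geq0,\ E_1,\ldots,E_k\text{ large}\bigr\}.
\]
Then $\Vert1\Vert_*=1$ and $\Vert F\phi_E\Vert_*\leq2\Vert F\Vert_*$. By convexity, every large $E$ satisfies
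\[
\E\bigl(\Vert Fg_u\Vert_*\mid u\in E\bigr)\geq\Vert F(1+\phi_E/4)\Vert_*\geq\tfrac12\Vert F\Vert_*.
\]
So for any $F$, the set of $u$ with $\Vert Fg_u\Vert_*<\frac12\Vert F\Vert_*$ is not large.

Let $u_1,\ldots,u_t$ be independent copies of $u$, and put $X_i=X(u_i)$. Exposing the $u_i$ one at a time, we see that $\Vert g_{u_1}\cdots g_{u_t}\Vert_*\geq2^{-t}$ with probability at least $1/2$. In that event, expanding the product gives integers $0<|h_i|\leq K$ such that
\[
Z=\sum_{i\leq t}h_iX_i\quad\text{lies in}\quad\mathcal S=\{z\in G:\ \Vert e_z\Vert_*\geq(2A)^{-t}\}.
\]
Outside that event, set all $h_i=1$.

\smallskip
\emph{Step 3: the order $k_2$ is small.} For every function $F$ and every coset of $\Gamma$, orthogonality gives
\begin{equation}\label{orth}
\frac1{|\Gamma|}\sum_{z\in z_0+\Gamma}|\E_m\,e_zF|^2\leq\max|F|^2\Bigl(\frac1{k_2}+\frac1M\Bigr).
\end{equation}
Indeed, as $p$ is coprime to $q$, only pairs $m,m'$ with $b^m\equiv b^{m'}\pmod{q_2}$ contribute.

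The $k$-th term in the definition of $\Vert e_z\Vert_*$ is at most $2^{-k}$. So for $z\in\mathcal S$ only $k\leq t\log_2(2A)$ matters. Since large sets have probability at least $1/(2t)$, every $z\in\mathcal S$ satisfies
\[
(2A)^{-t}\leq\sum_{0\leq k\leq t\log_2(2A)}(8t)^k\,\E_{v_1,\ldots,v_k}\Bigl|\E_m\,e_z\prod_{i\leq k}(g_{v_i}-1)\Bigr|,
\]
where the $v_i$ are independent copies of $u$. Average over a coset and use \eqref{orth} and \eqref{tsmall}. We find that $\mathcal S$ has density at most
\[
e^{O(t\log t)}\Bigl(\frac1{k_2}+\frac1M\Bigr)^{1/2}=N^{o(1)}\Bigl(\frac1{k_2}+\frac1M\Bigr)^{1/2}
\]
in every coset of $\Gamma$.

Suppose $k_2>N^{1/10}$. Then this density is at most $N^{-1/30}$. Add the $X_i\bmod\Gamma$ to the side information. Together with $\mathbf h$ it determines the coset of $Z$. As $Z\in\mathcal S$ with probability at least $1/2$,
\[
H(Z\mid\mathbf h)\leq\log|\Gamma|-\ell/60+\log2.
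\]
But Lemma~\ref{mult} gives $H(Z\mid\mathbf h)\geq\log|\Gamma|-O(t)$, which contradicts \eqref{tsmall}. Hence $k_2\leq N^{1/10}$.

\smallskip
\emph{Step 4: arithmetic progressions in the orbit.} Put $k=k_1k_2\leq2N^{1/5}$. Both $q_1$ and $q_2$ divide $b^k-1$, so $q\mid(b^k-1)^2$. With $y=(b^k-1)x$, the binomial theorem gives
\begin{equation}\label{prog}
b^{n+km}x\equiv b^nx+m\,b^ny\pmod1\qquad(n,m\geq0).
\end{equation}
Let $d=K!$. Then $dy\notin\mathbb{Z}$, since otherwise \eqref{prog} would give $\ord_q(b)\leq dk<N$. So the sequence $\theta_n=\Vert b^ndy\Vert$ is $k$-periodic and satisfies $\theta_n\geq1/q$. Moreover $\theta_{n+1}=b\theta_n$ whenever $\theta_n\leq1/(2b)$.

Call $n$ \emph{good} if $\theta_n\geq N^{-1/2}$, and \emph{bad} otherwise. A run of bad indices has length $O(L)$. The first index after such a run has $N^{-1/2}\leq\theta_n<bN^{-1/2}$, so it starts a run of $\gg\ell$ good indices. By periodicity, $\gg k\ell/L$ of the indices $0\leq n<k$ are good.

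For good $n$ we have $\Vert hb^ny\Vert\geq N^{-1/2}/d$ whenever $0<|h|\leq K$. Summing geometric series by means of \eqref{prog}, we get
\[
\sum_{0\leq m<\lfloor N/k\rfloor}g(b^{n+km}x)=O(N^{1/2})=o(N/k).
\]
Since $g\geq7/8$ outside $\cI$ and $g\geq-A$ everywhere, $\gg N/k$ of these points lie in $\cI$. Summing over the good $n<k$ gives $\cV(N)\gg N\ell/L$. For large $q$ this contradicts \eqref{few}.
\end{proof}

\subsection{Proofs from Section~\ref{s2}}

\begin{proof}[Proof of Theorem~\ref{main}]
Multiply $C$ and $x=p/q$ by a common denominator of the $t_j$. We may then assume $t_j\in\mathbb{Z}$, so that $f_j^{-1}(y)\equiv\pm b^{k_j}y\pmod1$. Let $k=\max k_j$. The image $E$ of $\bigcup_{0\leq i<k}(\pm b^iC)$ in $\mathbb{R}/\mathbb{Z}$ is compact and nowhere dense. Fix $\eta\in(0,1)$ and an interval $\cI$ at distance greater than $\eta$ from $E$. With $c_0$ from Corollary~\ref{orbit}, put
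\[
T=c_0T_\epsilon(q),\qquad M=\lceil2T(\operatorname{diam}C+3)\rceil.
\]
Assume that $|x-\xi|\leq\eta b^{-kM}$ for some $\xi\in C$. We show that then $x\in C$, with an ultimately periodic address of total length at most $M$. This proves both claims.

Let $(\omega_l)$ be an address of $\xi$. Let $\xi_l$ and $x_l$ be the images of $\xi$ and $x$ under $(f_{\omega_1}\circ\cdots\circ f_{\omega_l})^{-1}$, and let $n_l=k_{\omega_1}+\cdots+k_{\omega_l}$. Then $\xi_l\in C$ and
\[
\xi_l\equiv\pm b^{n_l}\xi,\quad x_l\equiv\pm b^{n_l}x\pmod1,\qquad|x_l-\xi_l|=b^{n_l}|x-\xi|.
\]
As $n_{l+1}-n_l\leq k$, all points $b^n\xi\bmod1$ lie in $E$. Hence $b^nx\bmod1\notin\cI$ for $0\leq n\leq kM$. By Corollary~\ref{orbit}, the $x_l$ lie in at most $2T$ classes modulo one.

The points $x_0,\ldots,x_M$ are within distance $1$ of $C$, so they take at most $M$ values. Thus $x_l=x_{l'}$ for some $l<l'\leq M$. This means that $x_l$ is the fixed point of $f_{\omega_{l+1}}\circ\cdots\circ f_{\omega_{l'}}$. So $x$ is the point of $C$ with address $\omega_1\ldots\omega_l(\omega_{l+1}\ldots\omega_{l'})^\infty$.
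\end{proof}

The next construction interleaves patterns of distinct prime periods. This device is familiar from unary automata, see Okhotin~\cite{okhotin}. We use a carry to detect the first moment at which all patterns coincide.

\begin{proof}[Proof of Proposition~\ref{lower}]
Choose $w\in W$ such that $w+1$ is a digit outside $W$. Let $\pi_1,\ldots,\pi_s$ be the first $s$ primes, $\Pi$ their product, and $B=b^{s+1}$. Let $a$ be the integer whose $s+1$ base $b$ digits are $w,b-2,\ldots,b-2,b-1$. Put
\[
\frac pq=\frac a{B-1}+\sum_{i=1}^s\frac{b^{i-1}}{B^{\pi_i}-1}=\sum_{m\geq1}a_mB^{-m},\qquad a_m=a+\sum_{i:\ \pi_i\mid m}b^{i-1}.
\]
The last $s$ digits of $a_m$ always lie in $\{0,b-2,b-1\}$. A carry reaches the leading digit exactly when $\Pi\mid m$, and it turns that digit into $w+1$.

So the digit $w+1\notin\{0,b-1\}$ occurs infinitely often in this expansion of $p/q$. The expansion is therefore unique, and $p/q\notin C_{b,W}$. The first $\Pi-1$ blocks use only digits in $W$, so $d(C_{b,W},p/q)\leq B^{1-\Pi}$. Finally $\log q\ll s^3\log s$ and $\log\Pi\gg s\log s$. Let $s\to\infty$.
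\end{proof}

\subsection{Proof of Theorem~\ref{sharp}}

\begin{proof}[Proof of (a)]
Let $Q=b^k-1$. Since $b^{km}\equiv1+mQ\pmod{Q^2}$, we have $\ord_q(b)=kQ$ and
\[
\Vert b^{n+km}/q\Vert\leq b^n(m+1)/Q.
\]
Let $0\leq n<k$ and $n+km<N$. A visit to $\cI$ requires $b^nN\geq Q/3$. This leaves $O(\log N)$ values of $n$, and each has at most $2N/k$ values of $m$. As $k\asymp\log q$, the claim follows.
\end{proof}

\begin{proof}[Proof of (b)]
Fix an integer $K>2A/\epsilon$. The sums of at most $K$ numbers of the form $b^{-j}$, $j\geq1$, make up a countable compact subset of $\mathbb{R}/\mathbb{Z}$. Let $\cI$ be an interval at positive distance from it.

For large $P$, let $\mathcal P$ be a set of $s=\lfloor P^{1-\epsilon}\rfloor$ primes in $[P,2P]$. Define the reduced fraction
\[
\frac pq=\sum_{\pi\in\mathcal P}\frac1{b^\pi-1}=\sum_{n\geq1}a_nb^{-n},\qquad a_n=\#\{\pi\in\mathcal P:\ \pi\mid n\}.
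\]
The numbers $\Phi_\pi=(b^\pi-1)/(b-1)$ are pairwise coprime, and $b$ has order $\pi$ modulo $\Phi_\pi$. Hence $\prod\Phi_\pi$ divides $q$, and $q$ divides $(b-1)\prod\Phi_\pi$. It follows that $q$ is coprime to $b$, that $\log q\asymp P^{2-\epsilon}$, and that $\ord_q(b)\geq P^s$. For large $P$ this gives $(2P)^K\leq N\leq\ord_q(b)$.

With $v=\lceil2\log_bP\rceil$ we have
\[
b^np/q\equiv\sum_{j=1}^va_{n+j}b^{-j}+O(1/P)\pmod1.
\]
So a visit to $\cI$ at time $n$ requires $a_{n+1}+\cdots+a_{n+v}>K$. As $v<P$, there must then be $K$ distinct primes in $\mathcal P$ that each divide one of $n+1,\ldots,n+v$. By the Chinese remainder theorem,
\[
\cV(N)\leq2N(sv/P)^K\leq2Nv^KP^{-\epsilon K}\leq N(\log q)^{-A}
\]
for large $P$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{arikan} E. Ar{\i}kan, Channel polarization: a method for constructing capacity-achieving codes for symmetric binary-input memoryless channels, \emph{IEEE Trans. Inform. Theory} 55 (2009), 3051--3073.

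\bibitem{bgnrs} J. B{\l}asiok, V. Guruswami, P. Nakkiran, A. Rudra, M. Sudan, General strong polarization, arXiv:1802.02718.

\bibitem{bourgain} J. Bourgain, Exponential sum estimates over subgroups of $\mathbb{Z}_q^*$, $q$ arbitrary, \emph{J. Anal. Math.} 97 (2005), 317--355.

\bibitem{bgk} J. Bourgain, A. Glibichuk, S. Konyagin, Estimates for the number of sums and products and for exponential sums in fields of prime order, \emph{J. London Math. Soc.} 73 (2006), 380--398.

\bibitem{bfr} R. Broderick, L. Fishman, A. Reich, Intrinsic approximation on Cantor-like sets, a problem of Mahler, \emph{Mosc. J. Comb. Number Theory} 1 (2011); arXiv:1106.0526.

\bibitem{cvy} S. Chow, P. Varj\'u, H. Yu, Counting rationals and diophantine approximation in missing-digit Cantor sets, arXiv:2402.18395.

\bibitem{cz} A. Cohen, D. Zakharov, Moderate-doubling sets in $\mathbb{F}_2^n$ intersect subspaces, arXiv:2512.19884.

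\bibitem{fs} L. Fishman, D. Simmons, Intrinsic approximation for fractals defined by rational iterated function systems: Mahler's research suggestion, \emph{Proc. London Math. Soc.} 109 (2014), 189--212.

\bibitem{ggmt} W. T. Gowers, B. Green, F. Manners, T. Tao, On a conjecture of Marton, \emph{Ann. of Math.} 201 (2025), 515--549.

\bibitem{ggmt2} W. T. Gowers, B. Green, F. Manners, T. Tao, Marton's conjecture in abelian groups with bounded torsion, arXiv:2404.02244.

\bibitem{gmt} B. Green, F. Manners, T. Tao, Sumsets and entropy revisited, \emph{Random Structures Algorithms} 66 (2025); arXiv:2306.13403.

\bibitem{korobov} N. M. Korobov, On the distribution of digits in periodic fractions, \emph{Mat. Sb.} 89 (1972), 654--670.

\bibitem{mahler} K. Mahler, Some suggestions for further research, \emph{Bull. Austral. Math. Soc.} 29 (1984), 101--108.

\bibitem{okhotin} A. Okhotin, Unambiguous finite automata over a unary alphabet, \emph{Inform. and Comput.} 212 (2012), 15--36.

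\bibitem{sch} J. Schleischitz, On intrinsic and extrinsic rational approximation to Cantor sets, \emph{Ergodic Theory Dynam. Systems} 41 (2021); arXiv:1812.10689.

\bibitem{shp} I. E. Shparlinski, On the arithmetic structure of rational numbers in the Cantor set, \emph{Bull. Aust. Math. Soc.} 103 (2021), 22--27.

\bibitem{tao} T. Tao, Sumset and inverse sumset theory for Shannon entropy, \emph{Combin. Probab. Comput.} 19 (2010), 603--639.

\bibitem{vandehey} J. Vandehey, Differencing methods for Korobov-type exponential sums, arXiv:1606.07911.

\end{thebibliography}

\end{document}
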